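\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,url,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem*{CV}{Theorem}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}\newcommand{\e}{\mathbf e}
\newcommand{\w}{\mathbf w}\newcommand{\OO}{\mathcal O}\newcommand{\LL}{\mathcal L}
\newcommand{\X}{\mathfrak X}\newcommand{\Y}{\mathcal Y}\newcommand{\V}{\mathcal V}
\newcommand{\PP}{\mathcal P}\newcommand{\Lalg}{L^{\mathrm{alg}}}
\newcommand{\wt}{\widetilde}\newcommand{\wh}{\widehat}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\vol}{\operatorname{vol}}\newcommand{\fil}{\operatorname{fil}}
\newcommand{\mat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}
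\title[Rankin--Selberg L-values modulo an arbitrary prime]{Central critical Rankin--Selberg L-values with anticyclotomic twists modulo an arbitrary prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Consider the central value of the Rankin product of a newform and a Hecke character of larger weight of an imaginary quadratic field. For any two primes $p\neq\ell$, we prove that its $p$-adic valuation stabilizes under anticyclotomic twists of $\ell$-power conductor. There is no condition on the level, and $p$ need not split. Under mild local hypotheses we compute the limit at split primes and at ramified primes that are not too small. At inert primes, non-vanishing modulo $p$ holds precisely for an explicit finite set of infinity types, and we determine the rate at which the valuation grows with the infinity type.
\end{abstract}
\maketitle

\section{Introduction}

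By a theorem of Washington \cite{Was}, the $p$-adic valuation of a Dirichlet L-value stabilizes under twists of $\ell$-power conductor, for a prime $\ell\ne p$. Hida \cite{Hi04} carried Sinnott's proof \cite{Si} over to CM fields. Brako\v cevi\'c \cite{Br} and Hsieh \cite[Theorem C]{Hs} applied Hida's method to the Rankin product of a newform and a Hecke character of larger weight of an imaginary quadratic field $M$. They assert, under conditions on $p$, $\ell$ and the level, that the normalized central value is a $p$-adic unit for almost all anticyclotomic twists. Throughout, \emph{almost all} means all but finitely many.

That method uses ordinary CM points, so it requires $p$ to split in $M$. It also rests on a density theorem in whose proof Venkatesh found a gap. The repair in \cite{Hi} yields infinitely many twists rather than almost all (see the introduction of \cite{BHTY}). For non-split $p$, the only results of this kind known to us concern Hecke L-values of infinity type $(1,0)$. They are due to Finis \cite{Fi} and to Burungale, He, Kobayashi and Ota \cite{BHKO}.

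Here we prove the analogue of Washington's theorem for these Rankin--Selberg values at every prime $p\ne\ell$, with no hypothesis on the level. We then decide when non-vanishing modulo $p$ survives at non-split primes. The answer depends strongly on the infinity type.

Let $-d$ be the discriminant of $M\subset\C$, let $R$ be its ring of integers and $\eta$ its quadratic character, and put $\vartheta=i\sqrt d$. Fix primes $p\neq\ell$ and an isomorphism $\C\cong\C_p$. Let $v_p$ be the valuation with $v_p(p)=1$. A \emph{unit} is a number of valuation zero. Choose $\Omega\in\C^\times$ so that $\Omega R$ is the period lattice of a N\'eron differential at $v_p$ on an elliptic curve with good reduction.

Let $f=\sum a_n\mathbf q^n$ be a normalized newform of weight $k\ge1$, level $N$ and any nebentypus. Let $\Pi$ be its unitary automorphic representation, $\psi$ the central character, and $\wh\Pi$ the base change to $M$. Let $m\ge0$ and $\kappa=k+2m$. Let $\lambda$ be a unitary Hecke character of $M$ with
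\[\lambda_\infty(z)=(z/\sqrt{z\bar z})^{\kappa},\qquad\lambda|_{\A^\times}=\psi^{-1}.\]
Up to a power of the norm, $\lambda$ has infinity type $(k+m,-m)$. Let $\X$ be the group of finite order characters of $\A_M^\times/M^\times\A^\times$ that are unramified outside $\ell$ and trivial on $M_q^\times$ for each prime $q\mid d$ other than $\ell$. It has finite index among the anticyclotomic characters of $\ell$-power conductor, and the other cosets are reached by twisting $\lambda$. For $\chi\in\X$ put
\[\Lalg(\chi)=\Bigl(\frac{2\pi}{\sqrt d}\Bigr)^{\kappa-1}\Gamma(k+m)\Gamma(m+1)\,\frac{L(\frac12,\wh\Pi\otimes\lambda\chi)}{\Omega^{2\kappa}},\]
where $L$ is the primitive L-function without its archimedean factor. This number is algebraic by \cite{Sh}.

Let $\Sigma$ be the set of primes $q\neq\ell$ with $\operatorname{Hom}_{M_q^\times}(\Pi_q,\lambda_q^{-1})=0$. By Tunnell and Saito \cite{Tu,Sa}, it consists of non-split primes dividing $N$, and the root number is $(-1)^{\#\Sigma}$ for almost all $\chi$. Only the case of even $\#\Sigma$ is therefore of interest. In (\ref{b}) we attach to almost every $\chi$ a sign $\epsilon(\chi)$ depending only on $\chi_\ell$. It is $+$ if $\ell$ splits, and it depends only on the parity of the conductor exponent if $\ell$ is inert.

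\begin{theorem}\label{main}
Let $p\neq\ell$, $f$ and $\lambda$ be as above, with $\#\Sigma$ even. There are $\mu^+,\mu^-\in\Q\cup\{\infty\}$, not both infinite, such that
\[v_p\bigl(\Lalg(\chi)\bigr)=\mu^{\epsilon(\chi)}\quad\text{for almost all }\chi\in\X.\]
One has $\mu^\pm\le\mu^\mp+2v_p(a_q)$ for every inert prime $q\nmid Np\ell$ at which $\lambda$ is unramified. In particular, both constants are finite unless $f$ has complex multiplication by $M$.
\end{theorem}

To compute the constants we impose the following conditions.

\begin{assumption}\label{ass}\leavevmode
\begin{itemize}
\item[(A1)] $p\nmid 2N$, and $\lambda$ is unramified at $p$.
\item[(A2)] $\Sigma=\emptyset$. If $q\neq\ell$ is a non-split prime at which $\Pi$ or $\lambda$ ramifies, then $\lambda_q$ does not factor through the norm, and $p\nmid q+1$ in case $q$ is inert.
\item[(A3)] $a_q$ is a unit for infinitely many inert primes $q$.
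\end{itemize}
\end{assumption}

\begin{theorem}\label{explicit}
Under Assumption \ref{ass}, $\mu^+$ and $\mu^-$ have a common finite value $\mu$.
\begin{enumerate}
\item If $p$ splits in $M$, then $\mu=0$.
\item If $p$ ramifies in $M$ and $p\geq k+3$, then $\mu=2v_p\bigl((k+m-1)!\bigr)-m$.
\item If $p$ is inert in $M$, then $\mu\ge0$ and
\[\mu=\frac{4m}{p^2-1}+O\bigl(\log(m+2)\bigr),\]
with an implied constant independent of $m$ and $\lambda$. Suppose also that $p>k$, and write $m=(p+1)J+r$ with $0\le r\le p$. Then $\mu=0$ if and only if one of the following holds:
\begin{itemize}
\item[(a)] $J+r\le p-k$;
\item[(b)] $J+r\le p-1$ and $r>p+1-k$;
\item[(c)] $J+r\le p-1$, $r=p+1-k$, and $a_p$ is a unit.
\end{itemize}
\end{enumerate}
\end{theorem}

For example, let $k=2$ and let $p=5$ be inert. Almost all twists are non-zero modulo $p$ when $m=0,1,2,3,6,7,8,12,13,18$. The same holds for $m=4$ exactly when $f$ is ordinary at $5$. In every other case almost all twists vanish modulo $p$. Proposition \ref{inert} gives the criterion at inert primes for every weight, and an exact formula for $\mu$ for many large $m$. We do not obtain a closed formula for every $m$ at an inert prime, nor at ramified primes $p<k+3$.

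The conditions on $\Sigma$ and $\lambda_q$ in (A2) hold once $\lambda$ is sufficiently ramified at the non-split primes in question. Part (1) is thus the assertion of \cite{Br}, for the primitive L-value and such $\lambda$. It excludes fewer primes $p$, and it allows any power of $\ell$ in $N$, a case left open there. Condition (A3) does not appear in \cite{Br}, but some such condition is needed. Indeed, if $f$ has complex multiplication by $M$ and $\ell$ is inert, then the L-function is a product of two self-dual Hecke L-functions whose root numbers alternate with the conductor exponent of $\chi$. When $p>2$, the \v Cebotarev theorem shows that (A3) holds as soon as some prime divides $d$ but not $Np$.

The proof expresses $\Lalg(\chi)$ as the square of a sum of values of a nearly holomorphic form at CM points. When $p$ does not split, we extend these values to a continuous $p$-adic automorphic form on a \emph{definite} quaternion algebra. For holomorphic forms this construction is due to Serre \cite{Se} modulo $p$ and to Howe \cite{Ho} in characteristic zero. It gives access to the theorem of Cornut and Vatsal \cite{CV}, which rests on Ratner's work. That theorem has been used for central values in the opposite range of weights, where the period depends on $f$ \cite{Va,BHKO,BHTY,Hu}. When $p$ splits, we replace Hida's density theorem by a monodromy argument in the style of Edixhoven and Richard \cite{Ed,ER}.

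The averaging over conjugate characters comes from \cite{Si,Hi04}, and vectors at $\ell$ playing the role of ours appear in \cite{BHTY}. In the end $\mu^\pm$ is read off from a supremum norm, which we compute with the Gross--Hopkins period map \cite{GH}. Lower bounds for the valuations of CM values at non-split primes were given by Katz \cite{Ka82} and by Larson and Smith \cite{LS}.

\tableofcontents

\section{Modular forms}

We assume from now on that $\#\Sigma$ is even. We write $|\cdot|$ for the absolute value of $\C_p$, and $|\cdot|_q$, $|\cdot|_\A$ for the usual local and adelic ones. A tilde denotes reduction to characteristic $p$. We put $\wh M=M\otimes\A_f$, and similarly for other $\Q$-algebras. A superscript $(p)$ removes the component at $p$.

\subsection{Adelic and classical forms}
Let $B$ be the indefinite quaternion algebra ramified exactly at $\Sigma$, let $\OO_B$ be a maximal order, and put $G=B^\times$. All reduced norms, and the norm of $M$, are written $\det$. Fix an embedding $M\subset B$. For $v\notin\Sigma$ identify $B_v$ with $\mathrm M_2(\Q_v)$ so that
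\[x+y\vartheta=\mat{x}{-dy}{y}{x}.\]
We arrange that $\OO_{B,v}=\mathrm M_2(\Z_v)$ for almost all $v$, and that $B$ has algebraic entries at $v=\infty$. If $\Sigma=\emptyset$, we take $B=\mathrm M_2(\Q)$ and $\OO_B=\mathrm M_2(\Z)$. Put $n(x)=\mat1x01$ and $a(y)=\mat y001$.

Let $\V$ be the $\lambda_\infty^{-1}$-eigenspace of $M_\infty^\times$ in the Jacquet--Langlands transfer of $\Pi$ to $G$. It is an irreducible representation of $G(\A_f)$. To $\phi\in\V$ corresponds a function $\Phi$ on $\mathfrak H\times G(\A_f)$, given by
\[\phi(g_\infty g)=\Phi(g_\infty\vartheta,g)\,j(g_\infty,\vartheta)^{-\kappa}\,|\det(g_\infty g)|_\A^{\kappa/2}\qquad(\det g_\infty>0).\]
It is the Maass--Shimura derivative $\delta_k^m$ of a holomorphic form of weight $k$. Here $\delta_k=\frac1{2\pi i}(\partial_z+\frac k{z-\bar z})$ and $\delta_k^m=\delta_{k+2m-2}\cdots\delta_k$.

\subsection{Algebro-geometric forms}
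A \emph{test object} is a quadruple $(A,\w,\omega,\LL)$. Here $A$ is an abelian surface with an action of $B$ up to isogeny, $\w$ generates its rational adelic Tate module over $\wh B$, $\omega:\operatorname{Lie}A\to\C^2$ is a $B$-linear isomorphism, and $\LL$ is a $B$-stable complement to the Hodge filtration in $H^1_{\mathrm{dR}}(A)$. For $z\in\mathfrak H$ put $\w_z=\binom z1$ and $A_z=\C^2/\OO_B\w_z$.

By the algebraic theory of nearly holomorphic forms (\cite[Chapter II]{Ka78}, \cite{Ha}), $\Phi$ extends to a function of test objects. This function is algebraic at finite level, polynomial in $\LL$, homogeneous of degree $-\kappa$ in $\omega$, and invariant under $B$-linear quasi-isogenies. It satisfies
\[\Phi(A_z,g^{-1}\w_z,2\pi i\cdot\mathrm{id},H^{0,1})=\Phi(z,g).\]
The moduli spaces and the action of $G(\A_f)$ on them are defined over a number field, and $\V$ is spanned by forms for which $\Phi$ is defined over $\bar\Q$. If $\Sigma=\emptyset$, then $A$ is the square of an elliptic curve, and this is Katz's usual description.

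\section{CM points on Shimura curves}

\subsection{Twists of a CM point}
Let $(A_0,\w_0,\omega_0,\LL_0)$ be the test object $(A_\vartheta,\w_\vartheta,\Omega\cdot\mathrm{id},H^{0,1})$. The field $M$ acts on $A_0$ by scalars, and $\LL_0$ is an eigenspace for this action. Choose a finite extension $L/\Q_p$, with ring of integers $\OO$, over which $(A_0,\omega_0,\LL_0)$ is defined and has good reduction. We take $L$ large enough that all endomorphisms of $A_0$ and $\wt A_0$ are defined. Put $X=A_0[p^\infty]$ and
\[D=\operatorname{End}^0_B(\wt A_0)^{\mathrm{op}}\supset M.\]
An element $\gamma\in D$ sends $\w_0^{(p)}$ to $\gamma^{(p)}\w_0^{(p)}$ for a unique $\gamma^{(p)}\in\wh B^{(p)}$. This gives an embedding $D\to\wh B^{(p)}$ extending that of $M$. If $p$ splits, then $D=M$. Otherwise $\wt A_0$ is supersingular, $D$ is a definite quaternion algebra, and $\wh D^{(p)}=\wh B^{(p)}$.

Let $\delta\in D_p^\times$. The Serre--Tate theorem \cite[\S1]{Ka81} gives an abelian surface $A_\delta$ over $\OO$ with $\OO_B$-action and $A_\delta[p^\infty]=X$, together with a $p$-power quasi-isogeny $\rho_\delta:\wt A_0\to\wt A_\delta$ inducing $\delta$ on $\wt X$. The formal lift is algebraic, because such surfaces carry a canonical principal polarization \cite[III.3]{BC}. We transport $\omega_0$, $\LL_0$ and $\w_{0,p}$ to $A_\delta$ through $X$, and $\w_0^{(p)}$ through $\rho_\delta$. For $\phi\in\V$ put
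\[F(\delta,g)=\Phi(A_\delta,g^{-1}\w_0,\omega_0,\LL_0)\qquad(g\in G(\A_f)).\]

For $\gamma\in D^\times$, the quasi-isogeny $\rho_{\gamma\delta}\circ\gamma^{-1}\circ\rho_\delta^{-1}$ induces the identity on $\wt X$. For $t\in M_p^\times$, the quasi-isogeny $\rho_{\delta t}\circ\rho_\delta^{-1}$ induces $t$. Both therefore lift to $\OO$, and we obtain
\begin{equation}\label{equiv}
F(\gamma\delta,\gamma^{(p)}g)=F(\delta,g),\qquad F(\delta t,g)=t_{\mathfrak p}^{-\kappa}F(\delta,tg).
\end{equation}
Here $t\mapsto t_{\mathfrak p}$ is the map $M_p\to\C_p$ induced by $M\subset\C\cong\C_p$.

We regard $F=F_\phi$ as a left $D^\times$-invariant function on $\Y=D_p^\times\times G(\A_f^{(p)})$. Let $\Y^\pm$ be the subset where $\eta(\det y)=\pm1$. The character $\wh\lambda(t)=\lambda(t)|\det t|_\A^{\kappa/2}t_{\mathfrak p}^\kappa$ of the compact group $\wh M^\times/M^\times$ is continuous, so its values are units. For $t\in\wh M^\times$ and $g\in G(\A_f^{(p)})$, (\ref{equiv}) gives
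\begin{equation}\label{values}
\begin{split}
\wh\lambda(t)F(tg)&=\lambda(t)|\det t|_\A^{\kappa/2}\,\Phi(A_0,(tg)^{-1}\w_0,\omega_0,\LL_0)\\
&=(2\pi i/\Omega)^\kappa\,|\det g|_\A^{-\kappa/2}\,\lambda(t)\phi(tg).
\end{split}
\end{equation}

\subsection{The supersingular case}
If $p$ does not split, then $\Y=\wh D^\times$, and $D^\times\backslash\Y$ is compact.

\begin{lemma}\label{cont}
If $p$ does not split, then $F:\Y\to\C_p$ is continuous.
\end{lemma}
\begin{proof}
The function $F$ is right invariant under an open subgroup of $G(\A_f^{(p)})$. After translating $\phi$, it suffices to treat $\delta\mapsto F(\delta,1)$. Enlarge $L$ so that the torsion points of $A_0$ at the level of $\Phi$ are rational.

Fix a large $j$. By Drinfeld's rigidity lemma \cite[1.1.3]{Ka81}, a fixed power of $p$ times any endomorphism of $\wt X$ lifts to $X\otimes\OO/p^j$. Hence every $\gamma\in D_p^\times$ close enough to $1$ lifts to an automorphism in $1+p^j\operatorname{End}(X\otimes\OO/p^j)$. Then $\rho_{\delta\gamma}\rho_\delta^{-1}$ lifts to an isomorphism $A_\delta\cong A_{\delta\gamma}$ modulo $p^j$, which is the identity on $X[p^j]$ and on de Rham cohomology. It respects the level structure, viewed as a torsion section. It also respects fixed integral multiples of $\omega_0$ and of the projector onto $\LL_0$.

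These data are classified by an $\OO$-scheme of finite type, independent of $j$, and the two test objects give $\OO$-points of it that are congruent modulo $p^j$. So the second tends to the first as $\gamma\to1$. Since $\Phi$ is algebraic, its values converge.
\end{proof}

In this case we put $\|\phi\|^\pm=\max_{\Y^\pm}|F|$.

\subsection{The ordinary case}\label{ordinary}
Suppose that $p$ splits. Replacing $A_0$ by a $p$-power isogenous surface does not change $F$. We may thus assume that $X=X^0\times X^{\text{\'et}}$. After rescaling $T_pX^0$, we may also assume that $\Phi$ is unchanged when $\w_{0,p}$ is moved by an element of $1+\operatorname{Hom}_{\OO_B}(T_pX^{\text{\'et}},T_pX^0)$. These choices depend only on the level of $\phi$ at $p$.

Let $K\subset G(\A_f^{(p)})$ be a small compact open subgroup fixing $\phi$, with $\eta(\det K)=1$. Let $\mathfrak I$ be the formal Igusa tower over $W(\bar\F_p)$. It classifies ordinary surfaces with $\OO_B$-action and level $K$, together with isomorphisms of the connected and \'etale parts of the $p$-divisible group with $X^0$ and $X^{\text{\'et}}$. Its special fibre is the inverse limit of smooth affine curves $I_j$. We use two standard facts.

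First, evaluation at the trivialization coming from $\omega_0$ and at the unit root subspace makes $\Phi$ an element of $\OO(\mathfrak I)\otimes\C_p$ (\cite[Chapter V]{Ka76}, \cite[Chapter II]{Ka78}). Each $y\in\Y$ defines a point $x(y)$ of $\mathfrak I$. The value there is $F(y)$, because $\LL_0$ is the unit root subspace. We denote this function on $\mathfrak I$ by $F$ as well.

Second, by Igusa's irreducibility theorem (see \cite{Hi09} for Shimura curves), the Weil pairing identifies the set of components of $I_j$ with $\A_f^\times/\Q_{>0}(1+p^j\Z_p)\det K$. The point $x(y)$ lies on the component labelled by $\det y$.

In this case we let $\|\phi\|^\pm$ be the supremum norm of $F$ on the components of $\mathfrak I$ where $\eta=\pm1$. If it equals $1$, then $F$ reduces to a non-zero regular function on the corresponding part of $I_j$, for large $j$.

\subsection{The norm}
In both cases $|F|\le\|\phi\|^\pm$ on $\Y^\pm$, and
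\begin{equation}\label{inv}
\|g\phi\|^{\epsilon}=\|\phi\|^{\epsilon\,\eta(\det g)}\qquad(g\in G(\A_f^{(p)})).
\end{equation}
Put $\|\phi\|=\max(\|\phi\|^+,\|\phi\|^-)$. If $\|\phi\|=0$, then by (\ref{values}) the form $\phi$ vanishes on $G(\Q)\A_M^\times G(\A_f^{(p)})$. This set maps onto $\A^\times$ under $\det$, and so it is dense in $G(\A)$ by strong approximation. Thus $\|\phi\|>0$ for $\phi\ne0$.

\section{An explicit Waldspurger formula}\label{sec:wald}

Let $\e=\prod\e_v$ be the standard character of $\A/\Q$. We realize $\Pi_v$ in its Kirillov model, so that $n(x)W(y)=\e_v(xy)W(y)$ and $a(b)W(y)=W(by)$. Put
\[[W_1,W_2]=\zeta_v(1)^{-1}\int_{\Q_v^\times}W_1(y)W_2(y)\psi_v^{-1}(y)\,d^\times y,\]
where $\vol(\Z_q^\times)=1$, and $d^\times y=dy/|y|_\infty$ at infinity. Then $[gW_1,g'W_2]=\psi_v(\det g)[W_1,W_2]$ for $g'=a(-1)ga(-1)$. Note that $t'=\bar t$ for $t\in M_v^\times$. On $T_v=M_v^\times/\Q_v^\times$ we use the measure giving volume $|d|_q^{1/2}$ to the image of $R_q^\times$, and volume $2$ to $T_\infty$.

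If $\Sigma=\emptyset$, Waldspurger's formula \cite{Wa}, in the form given in \cite[\S2]{Hs}, states for $\phi$ with Whittaker function $\prod\phi_v$ that
\begin{equation}\label{wald}
\Bigl(\int_{M^\times\A^\times\backslash\A_M^\times}\phi(t)\lambda\chi(t)\,dt\Bigr)^2=\Lambda(\tfrac12,\wh\Pi\otimes\lambda\chi)\prod_v\alpha_v(\phi_v).
\end{equation}
Here $\Lambda$ is the completed L-function, and
\[\alpha_v(W)=\frac{L(1,\eta_v)}{L(\frac12,\wh\Pi_v\otimes\lambda_v\chi_v)}\int_{T_v}[tW,W]\,\lambda_v\chi_v(t)\,dt.\]
In general, choose $\mathbf j\in B^\times$ with $\mathbf jt\mathbf j^{-1}=\bar t$ on $M$. At $v\in\Sigma$ use a non-degenerate pairing with the same equivariance for $g'=\mathbf jg\mathbf j^{-1}$. At the other places $\mathbf j\in M_v^\times a(-1)$. Then (\ref{wald}) holds up to a non-zero constant and the value of $\lambda\chi$ at a fixed idele \cite{Wa}.

\subsection{Places other than $\ell$}\label{test}
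At infinity $\phi_\infty(y)=y^{\kappa/2}(\delta_k^me^{2\pi iz})(y\vartheta)$ for $y>0$, and $\phi_\infty(y)=0$ for $y<0$. With $x=4\pi\operatorname{Im}z$, we have $\delta_k^me^{2\pi iz}=m!(-x)^{-m}L_m^{(k-1)}(x)e^{2\pi iz}$. The orthogonality relation for Laguerre polynomials gives
\begin{equation}\label{arch}
L(\tfrac12,\wh\Pi_\infty\otimes\lambda_\infty)\,\alpha_\infty=\frac2\pi\,d^{-\kappa/2}(4\pi)^{-\kappa}\,\Gamma(k+m)\Gamma(m+1).
\end{equation}

For a prime $q\ne\ell$, let $U_q$ be $T_q$ if $q$ is non-split, and the image of $R_q^\times$ if $q$ splits. We choose a vector $\phi_q$ on which the preimage of $U_q$ acts by $\lambda_q^{-1}$, and put
\[\beta_q=|d|_q^{1/2}\,\alpha_q(\phi_q)\vol(U_q)^{-2}.\]

If $q$ splits, then $h=\mat{\vartheta}{-\vartheta}11$ diagonalizes $M_q$, and we write $\lambda_q=(\lambda_1,\lambda_2)$ accordingly. Take $\phi_q=hW$, where $\lambda_1W$ is the normalized new vector of $\Pi_q\otimes\lambda_1$. Since $a(-1)h=h\mat0110$, the toric integral is the product of the two zeta integrals in the local functional equation. Hence $\beta_q$ is a root of unity times $\varepsilon(\frac12,\Pi_q\otimes\lambda_1,\e_q)$.

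If $q$ is non-split, then the $\lambda_q^{-1}$-eigenspace of $M_q^\times$ is a line, by the choice of $B$ \cite{Tu,Sa}. Let $\phi_q$ span it. Distinct eigenspaces are orthogonal for $[\ ,\ ]$, so $\beta_q\neq0$, and $\beta_q$ does not depend on $\chi$. When $\Pi_q$ and $\lambda_q$ are unramified we take
\begin{equation}\label{sph}
\phi_q=\sum_{t\in M_q^\times/\Q_q^\times R_q^\times}\lambda_q(t)\,tW^0.
\end{equation}
Here $W^0$ is the normalized spherical vector, translated when $q=2$ so as to be fixed by $R_2^\times$. The standard unramified computation gives $\alpha_q(W^0)=|d|_q^{1/2}$, and so $\beta_q=1$. For $q=2$ both hold up to a value of $\lambda_2$.

\subsection{The place $\ell$}
For $j\ge2$ let $T(j)\subset T_\ell$ be the image of $1+\ell^j\Z_\ell\vartheta$. It is isomorphic to $\Z_\ell$, and $T(j)^\ell=T(j+1)$. The group $\X$ is dual to the profinite group
\[\mathcal G=\wh M^\times\big/M^\times\A_f^\times\textstyle\prod_{q\neq\ell}U_q.\]
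Since $M^\times/\Q^\times$ is discrete in $\wh M^\times/\A_f^\times$, it meets $T(2)\prod_{q\neq\ell}U_q$ in a finite group, which is trivial because $T(2)$ is torsion free. So $T(2)$ embeds as an open subgroup of $\mathcal G$. Let $n=n(\chi)\geq2$ be minimal with $\chi(T(n))=1$. Only finitely many $\chi$ have a given $n$.

Fix $s\ge3$ with $\psi_\ell(1+\ell^s\Z_\ell)=1$, and let $W_s$ be the characteristic function of $1+\ell^s\Z_\ell$. For large $n$, the map $y\mapsto1+y\vartheta$ identifies $\ell^{n-s}\Z_\ell/\ell^n\Z_\ell$ with $T(n-s)/T(n)$, and $\lambda_\ell$ is trivial on $1+\ell^{n-s}\Z_\ell\vartheta$. We may therefore define $b\in d\ell^n\Z_\ell^\times$ and $\epsilon(\chi)$ by
\begin{equation}\label{b}
\chi_\ell(1+y\vartheta)=\e_\ell(dy/b)\quad(y\in\ell^{n-s}\Z_\ell),\qquad\epsilon(\chi)=\eta_\ell(b).
\end{equation}
The element $b$ is unique modulo $1+\ell^s\Z_\ell$, so the sign depends on neither $b$ nor $s$.

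\begin{lemma}\label{atl}
For large $n$, the group $1+\ell^{n-s}\Z_\ell\vartheta$ acts on $a(b)W_s$ through $(\lambda_\ell\chi_\ell)^{-1}$, and
\[\beta_\ell:=|d|_\ell^{1/2}\,\alpha_\ell(a(b)W_s)\vol(T(n-s))^{-2}\]
is a unit.
\end{lemma}
\begin{proof}
Put $t^b=a(b)^{-1}ta(b)$, so that $[ta(b)W_s,a(b)W_s]=\psi_\ell(b)[t^bW_s,W_s]$. Choose $e$ such that $W_s$ is fixed by $\mat10c1$ for $c\in\ell^e\Z_\ell$.

First let $t=1+y\vartheta$ with $by\in\ell^e\Z_\ell$. Then $t^b=n(-dy/b)\,a(1+dy^2)\mat10{by}1$, whence
\[t^bW_s(x)=\e_\ell(-dxy/b)\,W_s((1+dy^2)x).\]
Its pairing with $W_s$ vanishes unless $y\in\ell^{n-s}\Z_\ell$. For such $y$ it equals $\lambda_\ell\chi_\ell(t)^{-1}W_s$.

The remaining elements of $T_\ell$ are represented by $t=x+\vartheta$ with $x/b\in\ell^{-e}\Z_\ell$. For these,
\[t^b=b\cdot n(x/b)\,a\bigl((d+x^2)/b^2\bigr)\mat0{-1}10n(x/b).\]
The vectors $\mat0{-1}10n(x/b)W_s$ lie in a finite set independent of $\chi$, and each vanishes at large arguments. Since $(d+x^2)/b^2\to\infty$, the function $t^bW_s$ vanishes on $\Z_\ell^\times$ for large $n$.

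The local L-factor is $1$ for large $n$. Hence $\alpha_\ell=\psi_\ell(b)\ell^{-s}L(1,\eta_\ell)\vol(T(n-s))$. Finally, $\vol(T(n-s))$ is $L(1,\eta_\ell)$ times a power of $\sqrt\ell$.
\end{proof}

\subsection{The formula}
Our \emph{test vector} is $\phi=W_s\otimes\bigotimes_{q\neq\ell}\phi_q\in\V$. It does not depend on $\chi$. By (\ref{values}) and Lemma \ref{atl}, the sum
\[\PP(\chi)=\sum_{t\in\mathcal G/T(n-s)}\wh\lambda\chi(t)\,F(t\,a(b))\]
is well defined for almost all $\chi$.

\begin{proposition}\label{formula}
There is $C\in\Q$ such that $v_p(\Lalg(\chi))=2v_p(\PP(\chi))+C$ for almost all $\chi$. If $\Sigma=\emptyset$ and $p>2$, then $C=-\sum_{q\ne\ell}v_p(\beta_q)$.
\end{proposition}
\begin{proof}
The toric period of $a(b)\phi$ equals
\[2\vol(T(n-s))\prod_{q\ne\ell}\vol(U_q)\cdot|b|_\ell^{\kappa/2}(\Omega/2\pi i)^\kappa\,\PP(\chi).\]
For $\Sigma=\emptyset$, (\ref{wald}) and (\ref{arch}) therefore give
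\[\PP(\chi)^2=(-2)^{-\kappa}\,|b|_\ell^{-\kappa}\,\Lalg(\chi)\prod_q\beta_q.\]
In general there is a further factor whose valuation is independent of $\chi$. Each $v_p(\beta_q)$ is also independent of $\chi$.
\end{proof}

\section{Density of CM points}

In this section $n(1/\ell)$ is viewed in $G(\Q_\ell)$.

\begin{proposition}\label{density}
Let $\phi\in\V$ satisfy $n(1/\ell)\phi=\zeta\phi$, with $\zeta$ a primitive $\ell$-th root of unity. Let $t_1=1,t_2,\dots,t_h\in\wh M^\times$ have $\ell$-components that are pairwise distinct modulo $M^\times\Q_\ell^\times$, and let $c_1,\dots,c_h$ be units. Then for every $b\in\Q_\ell^\times$ close enough to $0$ there is $t\in\wh M^\times$ with
\[\Bigl|\sum_ic_iF(t_it\,a(b))\Bigr|=\|\phi\|^{\eta_\ell(b)}.\]
\end{proposition}

Suppose that this is false. Then there is a sequence $g_n=a(b_n)$, with $b_n\to0$ and constant sign $\eta_\ell(b_n)=\epsilon$, such that after scaling $\|\phi\|^\epsilon=1$ and
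\begin{equation}\label{relation}
\sum_i\wt c_i\,\wt F(t_itg_n)=0\qquad\text{for all $n$ and all }t\in\wh M^\times.
\end{equation}
By class field theory, the kernel of $\eta$ on $\A_f^\times$ is $\Q_{>0}\det\wh M^\times$. So for each $y\in\Y^\epsilon$ and each $n$ there is $t$ with $\det y\in\Q_{>0}\det(tg_n)$.

For non-split $p$ we use the following case of \cite[Corollary 2.10]{CV}. In the notation of that paper, the quaternion algebra is $D$ and the only set $S$ is the empty one.

\begin{CV}[Cornut--Vatsal]
Let $D\supset M$ be a definite quaternion algebra split at $\ell$, let $H\subset\wh D^\times$ be a compact open subgroup, and let the $t_i$ be as above. For $g\in D_\ell^\times$ outside finitely many classes in $M^\times\backslash\wh D^\times/H$, the following holds. If $t\in\wh M^\times$ and $y_1,\dots,y_h\in\wh D^\times$ satisfy $\det y_i\in\Q_{>0}\det(t_itg)$ for all $i$, then there is $t'\in\wh M^\times$ with $t_it'g\in D^\times y_iH$ for all $i$.
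\end{CV}

\begin{proof}[Proof of Proposition \ref{density} for non-split $p$]
By Lemma \ref{cont} and compactness, $\wt F$ on $\Y^\epsilon$ is right invariant under some $H$ with $\eta(\det H)=1$. Since $g_n^{-1}\vartheta g_n$ tends to infinity, the theorem applies to $g_n$ for large $n$. Given $y\in\Y^\epsilon$, choose $t$ with $\det y\in\Q_{>0}\det(tg_n)$. Apply the theorem to the two tuples
\[(y,t_2tg_n,\dots,t_htg_n)\quad\text{and}\quad(y\,n(1/\ell),t_2tg_n,\dots,t_htg_n).\]
Subtracting the two resulting instances of (\ref{relation}) gives $\wt F(y)=\wt\zeta\,\wt F(y)$. As $\ell\neq p$, we have $\wt\zeta\ne1$. So $\wt F$ vanishes on $\Y^\epsilon$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{density} for split $p$]
Take $I=I_j$ with $j$ large, and a component $C$ of sign $\epsilon$ on which $\wt F\neq0$. Since $x(y)$ and $x(y\,n(1/\ell))$ lie on the same component, $\wt F$ is not constant on $C$. Choose $\tau_n\in\wh M^\times$ with $x(\tau_ng_n)\in C$, and put $z_n=(x(t_i\tau_ng_n))_i\in I^h$.

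Let $Z\subset I^h$ be minimal among the closed subsets containing $z_n$ for infinitely many $n$, and discard the other $n$. Then $Z$ is irreducible, and each non-empty open subset of $Z$ contains almost all $z_n$. The endomorphism rings of the coordinates of $z_n$ are orders of $M$ whose conductors tend to infinity. So each projection $Z\to I$ is non-constant.

Let $A_1,\dots,A_h$ be the corresponding surfaces over the function field $\mathcal K$ of $Z$. Choose a split prime $q\nmid2p\ell$ at which the level is $\GL_2(\Z_q)=\OO_{B,q}^\times$. The absolute Galois group of $\mathcal K$ acts $\OO_B$-linearly on the modules $T_qA_i$, through $\SL_2(\Z_q)^h$. We claim that its image is open.

Its image in each factor is open, by the description of components in \S\ref{ordinary} at $q$-power levels. Suppose that the claim fails. A subalgebra of a product of simple Lie algebras that surjects onto each pair of factors is the whole product \cite{Ri}. By Goursat's lemma, the Lie algebra of the image in some pair of factors $i\ne i'$ is then the graph of conjugation by an element of $\GL_2(\Q_q)$. So over a finite extension of $\mathcal K$ there is a $B$-linear Galois equivariant isomorphism $V_qA_i\cong V_qA_{i'}$, unique up to scalars.

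Descend to a finitely generated field. Its Galois group acts on this line of maps by a character, whose square is trivial by the Weil pairing. By the isogeny theorem of Zarhin and Mori \cite[Chapter XII]{MB}, $A_i$ and $A_{i'}$ are $\OO_B$-linearly isogenous over a finite extension. This isogeny specializes to an isogeny of fixed degree at almost all $z_n$. Since $D=M$, there are thus $\alpha_n\in M^\times$ such that the elements $g_n^{-1}(\alpha_nt_i/t_{i'})g_n$ stay in a compact subset of $\Y$.

Write $(\alpha_nt_i/t_{i'})_\ell=x_n+y_n\vartheta$. Then $\mat{x_n}{-dy_n/b_n}{b_ny_n}{x_n}$ stays in a compact subset of $\GL_2(\Q_\ell)$. It follows that $y_n\to0$ and that $\alpha_n$ stays in a compact subset of $\wh M^\times$. But $M^\times$ is discrete in $\wh M^\times$, so $\alpha_n$ takes finitely many values, and $y_n=0$ for large $n$. This contradicts the hypothesis on the $t_i$ and proves the claim.

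Let $\varpi=(q,1)\in M_q^\times$, and let $e$ be a large integer such that $\det\varpi^e$ is trivial in the component group of $I$. Consider the finite \'etale cover of $Z$ classifying tuples of $\OO_B$-stable subgroups $H_i\subset A_i$ isomorphic to $(\Z/q^e)^2$. Its fibre is $\mathbb P^1(\Z/q^e)^h$. By (\ref{relation}) with $t=\tau_n\varpi^e$, the function $\sum\wt c_i\wt F(A_i/H_i)$ vanishes at a point above each $z_n$. It therefore vanishes at a point above the geometric generic point of $Z$, and on the Galois orbit of that point.

By the claim, this orbit contains at least $cq^e$ tuples that differ only in $H_1$, with $c>0$ independent of $e$. The corresponding points $A_1/H_1$ lie on $C$. They are distinct, because $\operatorname{End}_{\OO_B}(A_1)=\Z$ by the claim. So the non-constant function $\wt F$ on $C$ takes a single value at $cq^e$ geometric points. This is impossible once $cq^e$ exceeds its degree.
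\end{proof}

\section{Stability of the valuations}

\begin{proof}[Proof of Theorem \ref{main}]
Write $\mathcal G=\Delta\times\Gamma$, with $\Delta$ finite and $\Gamma\cong\Z_\ell$. Choose representatives $t_1=1,\dots,t_h\in\wh M^\times$ of $\Delta$.

We first check that they satisfy the hypothesis of Proposition \ref{density}. Suppose that $t$ has finite order $e$ in $\mathcal G$ and that $t_\ell\in M^\times\Q_\ell^\times$. We may assume that $t_\ell=1$. Write $t^e=\alpha u$ modulo $\A_f^\times$, with $\alpha\in M^\times$ and $u\in\prod_{q\ne\ell}U_q$. The component at $\ell$ shows that $\alpha\in\Q^\times$. Each $T_q/U_q$ is torsion free, so $t$ is trivial in $\mathcal G$, as required.

Next we choose $s$. Start with any admissible $s_0$. The line of the test vector is cut out in $\V$ by eigenvector conditions with algebraic eigenvalues. So we may scale it so that $\Phi$ is defined over $\bar\Q$. Enlarge $L$ so that $\Phi$ is defined over $L$, and so that $L$ contains the roots of unity of order $\ell^{s_0}\#\Delta$ and the values of $\lambda|\det|_\A^{\kappa/2}$ on $\wh M^\times$. Let $\ell^s$ be the number of $\ell$-power roots of unity in $L$. Then $W_s$ is the average of $\e_\ell(-x)n(x)W_{s_0}$ over $x\in\ell^{-s}\Z_\ell$. Hence the test vector $\phi$ for this $s$ is also defined over $L$.

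Let $n=n(\chi)$ be large, so that $T(n-s)\subset\Gamma$. Then $\chi(t)\in L$ if and only if $t\in\Delta\times T(n-s)$. For $\sigma\in\operatorname{Gal}(\bar\Q_p/L)$, the conjugate $\chi^\sigma$ therefore has the same $n$ and $b$ as $\chi$. By complex multiplication, $\sigma\w_0=t_\sigma^{-1}\w_0$ for some $t_\sigma\in\prod_qR_q^\times$. The first line of (\ref{values}) then gives
\[\sigma\PP(\chi)=(\lambda\chi^\sigma)(t_\sigma)^{-1}\,\PP(\chi^\sigma).\]
In particular, $|\PP(\chi^\sigma)|=|\PP(\chi)|$.

The degree $[L(\chi):L]$ is a power of $\ell$, and every $\ell$-power root of unity outside $L$ has trace zero. Averaging $\chi^\sigma(t)^{-1}\PP(\chi^\sigma)$ over the conjugates of $\chi$, we obtain
\[\Bigl|\sum_i\wh\lambda\chi(t_i)\,F(t_it\,a(b))\Bigr|\le|\PP(\chi)|\le\|\phi\|^{\epsilon(\chi)}\qquad\text{for all }t\in\wh M^\times.\]
The second inequality is clear from the definition of $\PP(\chi)$. The tuple $(\wh\lambda\chi(t_i))_i$ takes finitely many values, and $n(1/\ell)\phi=\e_\ell(1/\ell)\phi$. Proposition \ref{density} now gives
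\begin{equation}\label{stable}
|\PP(\chi)|=\|\phi\|^{\epsilon(\chi)}\qquad\text{for almost all }\chi.
\end{equation}
By Proposition \ref{formula}, we may take $\mu^\pm=C-2\log_p\|\phi\|^\pm$. These are not both infinite, since $\|\phi\|>0$.

Finally, let $q\nmid Np\ell$ be an inert prime at which $\lambda$ is unramified. Then $\phi_q$ is spherical, so $q^{1-k/2}a_q\phi$ is a sum of translates $g\phi$ with $g\in G(\Q_q)$ and $\eta(\det g)=-1$. By (\ref{inv}), $|a_q|\,\|\phi\|^\mp\le\|\phi\|^\pm$, which is the asserted inequality. If $f$ does not have complex multiplication by $M$, then $a_q\ne0$ for some such $q$.
\end{proof}

\section{Non-vanishing of L-values modulo $p$}

We now work under Assumption \ref{ass}. By (A3) and Theorem \ref{main}, $\mu^+=\mu^-=\mu=C-2\log_p\|\phi\|$. Since (\ref{stable}) is insensitive to scaling, we are free to normalize the local vectors.

\subsection{Removing the primes other than $p$}
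Let $\phi^\flat\in\V$ have the same component at $p$ as $\phi$, the characteristic function of $\Z_\ell^\times$ at $\ell$, and the normalized new vector at every other prime. The following is a form of Ihara's lemma. For integral Kirillov models, compare \cite{Vi}.

\begin{lemma}\label{ihara}
For $q\neq p,\ell$, the supremum $\sup|W|$ is a finite $\GL_2(\Q_q)$-invariant norm on the Kirillov model of $\Pi_q$. Moreover $\|\phi\|=\|\phi^\flat\|\prod_{q\neq p,\ell}\sup|\phi_q|$.
\end{lemma}
\begin{proof}
Let $q\ne p$, and fix all components of a pure tensor except the one at $q$. By (\ref{inv}), $\|\cdot\|$ becomes an invariant ultrametric norm on $\Pi_q$. Multiplication by the characteristic function of $y+q^j\Z_q$ is the average of $\e_q(-xy)n(x)$ over $x\in q^{-j}\Z_q$, so it does not increase the norm. For fixed $j\geq1$, the characteristic functions of the cosets of $1+q^j\Z_q$ are permuted transitively by the $a(y)$. It follows that they all have the same norm $c$ as the characteristic function of $\Z_q^\times$. Thus $\|W\|\ge c\sup|W|$, with equality when $W$ has compact support in $\Q_q^\times$. For $q=\ell$ this lets us replace $W_s$ by the characteristic function of $\Z_\ell^\times$.

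Now let $q\ne\ell$, with $W_s$ as the component at $\ell$. Suppose that $1=\|W\|>c\sup|W|$. Each $(n(x)-1)W$ has compact support, hence norm less than $1$. So the corresponding non-zero function $\wt F$ is invariant under all $n(x)$ with $x\in\Q_q$. It is also invariant under an open subgroup, hence under $\SL_2(\Q_q)$.

Then $\wt F(y)$ depends only on $\det y$. For non-split $p$ this is strong approximation for $D$. For split $p$ it holds because $x(y\SL_2(\Q_q))$ is an infinite subset of a component of $I_j$. This contradicts $F(y\,n(1/\ell))=\e_\ell(1/\ell)F(y)$. Hence $\|W\|=c\sup|W|$ for all $W$. The normalized new vector has supremum $1$, and the product formula follows.
\end{proof}

\begin{lemma}\label{units}
The vectors $\phi_q$ for $q\neq p,\ell$ can be scaled so that $\sup|\phi_q|=1$ and $\beta_q$ is a unit. Hence $\mu=-2\log_p\|\phi^\flat\|$.
\end{lemma}
\begin{proof}
If $q$ splits, then $\sup|hW|=\sup|W|=1$. The Atkin--Lehner element sends a normalized new vector to the $\varepsilon$-factor times a twist of another normalized new vector. So the $\varepsilon$-factor is a unit, by Lemma \ref{ihara}. In the situation of (\ref{sph}), $\phi_q$ is a translate of $W$ or of $W+c\,a(q^{-1})W$, where $W$ is normalized spherical and $c$ is a unit. So its supremum is $1$, and $\beta_q$ is a unit.

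In the remaining case (A2) applies, and the profinite group $T_q$ has order prime to $p$. Thus $\vol(T_q)$ and $L(1,\eta_q)$ are units. Since $\lambda_q$ is non-trivial on the elements of norm one, $L(\frac12,\wh\Pi_q\otimes\lambda_q)=1$ unless $\Pi_q$ is a supercuspidal induced from a character $\xi$ of $M_q^\times$. In that case $\xi\lambda_q$ restricts to $\eta_q$ on $\Q_q^\times$. The L-factor is then $1$ for ramified $q$, and a power of $1+q^{-1}$ for inert $q$. So it is always a unit. Scale $W=\phi_q$ to have supremum $1$. It remains to show that $[W,W]$ is a unit.

Let $\mathcal N$ be the unit ball of the supremum norm, and let $\mathcal N^\vee$ be the set of vectors whose pairing with $\mathcal N$ is integral. Both are stable under $\GL_2(\Q_q)$. Since $\zeta_q(1)^{-1}\vol(1+q^j\Z_q)=q^{-j}$, the compactly supported elements of $\mathcal N$ lie in $\mathcal N^\vee$. So $(g-1)\mathcal N\subset\mathcal N^\vee$ for $g=n(x)$, and hence for all $g\in\SL_2(\Q_q)$. Take $g=t$ of norm one with $\lambda_q(t)\ne1$. By Hilbert's Theorem 90, $\lambda_q(t)$ is a root of unity of order prime to $p$. Thus $W\in\mathcal N^\vee$, and $|[W,W]|\le1$.

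Conversely, let $W'$ be the characteristic function of a small ball around $y\in\Q_q^\times$. Its projection to the $\lambda_q^{-1}$-eigenline is an average over $T_q$, so it equals $cW$ with $|c|\le1$. Then $|W(y)|=|[W,W']|=|c|\,|[W,W]|$. Taking the supremum over $y$ gives $|[W,W]|\ge1$.

Finally, $\beta_p$ is a unit by (A1) and \S\ref{test}. So $C=0$ in Proposition \ref{formula}.
\end{proof}

Put $f^\flat=\sum_{\ell\nmid n}a_n\mathbf q^n$, a $p$-integral form on $\Gamma_1(N\ell^3)$. Let $F_m$ be the function on $\Y$ attached to $\delta_k^mf^\flat$. If $p\nmid d$, then $F_{\phi^\flat}=F_m$. If $p\mid d$, then (\ref{sph}) and (\ref{equiv}) give
\begin{equation}\label{ram}
F_{\phi^\flat}(y)=F_m(y)+\wh\lambda(\vartheta_p)F_m(y\vartheta_p).
\end{equation}
We now work with elliptic curves in place of their squares. We have $E_0=\C/\Z[\vartheta]$. As $p$ is odd, $\omega_0$ is a N\'eron differential at $p$, and $R_p$ acts on $E_0[p^\infty]$.

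\begin{proof}[Proof of Theorem \ref{explicit}(1)]
Up to a unit, $F_m$ is the $p$-adic modular form with expansion $\sum_{\ell\nmid n}n^ma_n\mathbf q^n$ \cite[2.6.7 and 2.6.27]{Ka78}. Its norm is $1$ by the $\mathbf q$-expansion principle.
\end{proof}

\subsection{Expansions at a supersingular point}
Suppose that $p$ does not split. Then $F_m(y)$ is the value of $\delta_k^mf^\flat$ at an elliptic curve $E_y$ with level structure, equipped with $\omega_0$ and $\LL_0$. The reduction $\wt E_y$ runs over all supersingular points of $Y_1(N\ell^3)$. Replacing $y$ by $y\gamma$, with $\gamma\in\OO_{D_p}^\times$, fixes $\wt E_y$ and moves $(\omega_0,\LL_0)$ by the action of $\gamma$ on $H^1_{\mathrm{cris}}(\wt E_y)$.

We recall the period map in height two \cite[\S\S22 and 25]{GH}. The deformation ring of a supersingular point is $W(\bar\F_p)[[u]]$. For a suitable coordinate $u$ there are a generator $\omega_u$ of the Hodge bundle, and a basis $e_0,e_1$ of $H^1_{\mathrm{cris}}$, such that $\omega_u=Y_0(u)e_0+Y_1(u)e_1$. Here $e_0,e_1$ are viewed as horizontal sections on the open unit disc, $Y_0(0)=1$, $Y_1(0)=0$, and
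\begin{equation}\label{GH}
Y_0(u)=Y_0(u^{p^2})+p^{-1}uY_1(u^p),\qquad Y_1(u)=Y_1(u^{p^2})+uY_0(u^p).
\end{equation}
Frobenius sends $e_0$ to $pe_1$ and $e_1$ to $e_0$. Hence $\OO_{D_p}$ acts through the maps
\begin{equation}\label{action}
e_0\mapsto\alpha e_0+p\beta e_1,\qquad e_1\mapsto\bar\beta e_0+\bar\alpha e_1\qquad(\alpha,\beta\in\Z_{p^2}).
\end{equation}
The cup product $\langle e_0,e_1\rangle$ is a unit. By the Kodaira--Spencer isomorphism, $\varepsilon=Y_0Y_1'-Y_1Y_0'$ is a unit of the deformation ring.

By induction on the degree, (\ref{GH}) shows that $Y_0$ and $Y_1/u$ lie in $\Z_p[[u^{p+1}/p]]$ and have constant term $1$. So $w=Y_1/Y_0$ is a coordinate on the disc $v_p(u)>1/(p+1)$, on which $Y_0$ takes unit values. Each $E_y[p^\infty]$ is a canonical lift in the sense of \cite{Gr}. It is defined over $W(\bar\F_p)$ if $p$ is inert, and over a ramified quadratic extension otherwise. So $E_y$ lies in this disc. Write
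\[f^\flat=g(u)\,\omega_u^k=h(w)\,(e_0+we_1)^k,\qquad h=gY_0^k=\sum_nc_nw^n,\]
where $g$ has integral coefficients.

Given a line $\LL$, define $\nu$ by $e_1\equiv\nu(e_0+we_1)$ modulo $\LL$. Katz's construction of $\delta_k$ from the Gauss--Manin connection reads $\delta_k=\pm\langle e_0,e_1\rangle^{-1}(\partial_w+k\nu)$ in these coordinates, with $\partial_w\nu=-\nu^2$. This is the complex formula, with $w$ and $\nu$ in place of $z$ and $1/(z-\bar z)$. Consequently, at the differential $e_0+we_1$ and up to a constant unit, $\delta_k^mf^\flat$ equals
\begin{equation}\label{delta}
m!\,\Psi_m(w,\nu),\qquad\Psi_m(w,\nu)=\sum_{j=0}^m\binom{k+m-1}j\nu^j\,\frac{h^{(m-j)}(w)}{(m-j)!}.
\end{equation}

\begin{lemma}\label{coeff}
Let $n=(p+1)J+r$ with $0\le r\le p$, and put $a=k+n-1$. Then
\[p^Jc_n=\binom aJc_r+\sum_{i=1}^J\binom a{J-i}\gamma_{n,i},\qquad v_p(c_r)\geq0,\quad v_p(\gamma_{n,i})\ge\frac{2i}3.\]
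In particular, $v_p(c_n)\ge-\lfloor n/(p+1)\rfloor$.
\end{lemma}
\begin{proof}
Let $\mathcal U$ be the group of series $1+\sum_{i\ge1}b_iu^{(p+1)i}$ with $v_p(b_i)\ge-i/p$. By (\ref{GH}), $Y_1=uV$ and $Y_0=V_0+p^{-1}u^{p+1}V_1$, with $V,V_0,V_1\in\mathcal U$. Since $dw=\varepsilon Y_0^{-2}du$, we have
\[c_n=\operatorname{Res}\frac{h\,dw}{w^{n+1}}=[u^n]\bigl(g\varepsilon Y_0^aV^{-n-1}\bigr)=\sum_j\binom ajp^{-j}\,[u^{n-(p+1)j}]\bigl(g\varepsilon V_1^jV_0^{a-j}V^{-n-1}\bigr),\]
where $[u^n]$ extracts a coefficient. For $j=J-i$, the last coefficient has valuation at least $-i/p$, and $i-i/p\geq2i/3$. For $j=J$ it is $[u^r](g\varepsilon)$, which equals $c_r$ by the case $n=r$.
\end{proof}

We shall use the elementary bound $v_p\binom{A+i}i\le\max_{1\le j\le i}v_p(A+j)$, valid for $A\geq0$ and $i\geq1$.

\subsection{Ramified primes}
\begin{proof}[Proof of Theorem \ref{explicit}(2)]
At $E_y$, the element $\vartheta$ acts as a uniformizer of $\OO_{D_p}$. In (\ref{action}) this means that $p\mid\alpha$ and that $\beta$ is a unit. Its eigenlines are the Hodge line and $\LL_0$. They are spanned by $e_0+we_1$ and $e_0+w'e_1$, where $w,w'$ are the roots of $\bar\beta x^2+(\alpha-\bar\alpha)x-p\beta$. Hence $v_p(w)=v_p(w-w')=\frac12$, and $\nu=1/(w-w')$. We rewrite (\ref{delta}) as
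\[m!\,\Psi_m=\frac{(k+m-1)!}{(k-1)!}\,\nu^m\sum_{i=0}^m\binom mi\binom{k+i-1}i^{-1}\nu^{-i}\,\frac{h^{(i)}(w)}{i!}.\]
By Lemma \ref{coeff}, $v_p(h^{(i)}(w)/i!)\ge-i/(p+1)$. Since $p\ge5$, the $i$-th term has valuation at least $i/3-v_p\binom{k+i-1}i$. For $i\le3$ the binomial coefficient is a unit, because $k\le p-3$. For $i\ge4$ its valuation is at most $\lfloor\log_p(k+i-1)\rfloor<i/3$. So the sum is congruent to $h(w)$, and hence to $g(0)$.

The reduction of $f^\flat$ is a non-zero cusp form of weight less than $p$, so it is not divisible by the Hasse invariant. Thus $g(0)$ is a unit at some supersingular point, and
\[\min_yv_p(F_m(y))=v_p((k+m-1)!)-m/2.\]

It remains to exclude cancellation in (\ref{ram}). Scale $F_m$ to have norm $1$, and write $\omega_0=x(e_0+we_1)$ with $x$ a unit. Up to factors congruent to $1$, an automorphism (\ref{action}) multiplies $x$ by $\alpha$ and $\nu$ by $\alpha/\bar\alpha$. So $\wt F_m$ transforms under $\OO_{D_p}^\times$ by the character $\alpha^{-\kappa}(\alpha/\bar\alpha)^m=\alpha^{-k}(\alpha\bar\alpha)^{-m}$ of $\F_{p^2}^\times$. Its translate by $\vartheta_p$ transforms by the Frobenius conjugate character. The two characters differ, because $p+1\nmid k$. Hence $F_{\phi^\flat}$ has the same norm as $F_m$, and Lemma \ref{units} gives the formula.
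\end{proof}

\subsection{Inert primes}
Let $p$ be inert. For every $m\ge0$ put $\mu(m)=2\min_yv_p(F_m(y))$. By Lemma \ref{units}, this is the constant $\mu$ of Theorem \ref{explicit}.

Let $\wt f$ be the reduction of $f^\flat$, and let $\theta=\mathbf q\,d/d\mathbf q$. Write $\fil$ for the filtration of a form modulo $p$ on $\Gamma_1(N\ell^3)$, that is, the least weight in which its $\mathbf q$-expansion occurs. Define $m_0$ by $1\le m_0\le p$ and $m_0\equiv1-k\pmod p$. The following holds in every weight.

\begin{proposition}\label{inert}
Write $m=(p+1)J+r$ with $0\le r\le p$. Put $r_0=0$ if $r<m_0$, and $r_0=m_0$ otherwise.
\begin{enumerate}
\item We have $\mu(m)\ge2v_p(m!)-2J\ge0$. Moreover $\mu(m)=0$ if and only if $J+r\le p-1$, $\mu(r)=0$, and $p\nmid\prod_{0\le j<J}(k+r+j)$.
\item If $r\le p-1$, then $\mu(r)=0$ if and only if $\fil(\theta^{r_0}\wt f)\ge k+2r_0-(r-r_0)(p-1)$.
\item If $\mu(r)=0$ and $v_p(k+m-J+j)\le j/2$ for all $j\ge0$, then $\mu(m)=2v_p\bigl(m!\binom{k+m-1}J\bigr)-2J$.
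\item We have $\mu(m)=4m/(p^2-1)+O(\log(m+2))$.
\end{enumerate}
\end{proposition}
\begin{proof}
The fibre at $u=0$ is a canonical lift for $\Z_{p^2}$, with eigenlines spanned by $e_0$ and $e_1$. By uniqueness of canonical lifts \cite{Gr}, we may centre the coordinates at any given $E_y$. Then $F_m(y)$ is a unit times $m!\,c_m$. By (\ref{action}), the points $E_{y\gamma}$ in the same residue disc are given by
\begin{equation}\label{points}
w=pz,\qquad\nu=-\bar z/(1-pz\bar z)\qquad(z\in\Z_{p^2}).
\end{equation}

(1) We have $v_p(m!)\ge J$, with equality exactly when $J+r\le p-1$. By Lemma \ref{coeff}, $p^Jc_m$ is integral and congruent to $\binom{k+m-1}Jc_r$. For $J<p$ this binomial coefficient is congruent to $\prod_{0\le j<J}(k+r+j)/J!$. For $r<p$, the coefficient $c_r$ is a unit at some centre exactly when $\mu(r)=0$.

(2) By Lemma \ref{coeff}, at the points (\ref{points}) we have
\[\Psi_r\equiv\sum_{j=0}^r\binom{k+r-1}j(-\bar z)^jc_{r-j}.\]
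By Lucas's theorem, the binomial coefficient is a unit exactly for $j\le r-r_0$. The right side has degree less than $p^2$ in $\bar z$. So $\mu(r)=0$ if and only if one of $c_{r_0},\dots,c_r$ is a unit at some supersingular point.

The form $\delta_k^{r_0}f^\flat$ is integral, since the Gauss--Manin connection and the Kodaira--Spencer isomorphism are. It has degree less than $p$ in $\LL$. Its derivative with respect to $\LL$ is, up to a unit, $r_0(k+r_0-1)\delta_k^{r_0-1}f^\flat$, which vanishes modulo $p$. So its reduction is a holomorphic form of weight $k+2r_0$, with expansion $\theta^{r_0}\wt f$.

To find its local expansion, use the integral line $\LL$ spanned by $\nabla_{\partial_u}\omega_u=Y_0'e_0+Y_1'e_1$. For this line $\nu=O(u^p)$. Also $w=u+O(u^{p+2})$ and $Y_0=1+O(u^{p+1})$. By (\ref{delta}), the local expansion is a unit times $h^{(r_0)}(u)+O(u^p)$. So the condition above says that the reduction vanishes to order at most $r-r_0$ at some supersingular point. The Hasse invariant has simple zeros at exactly these points, and (2) follows.

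(3) By (1), $\mu(r)=0$ forces $r\le p-1$. For $a=k+m-1$ we have
\begin{equation}\label{ratio}
\binom a{J-i}\Big/\binom aJ=\binom Ji\Big/\binom{a-J+i}i.
\end{equation}
The hypothesis gives $v_p\binom{a-J+i}i\le(i-1)/2$. So $p^Jc_m/\binom aJ\equiv c_r$ at every centre, by Lemma \ref{coeff}.

(4) The lower bound follows from (1). For the upper bound, choose a centre with $c_0\ne0$. This is possible because $h$ has finitely many zeros with $v_p(w)\ge1$. Let $m$ be large. Let $Q$ be the least power of $p$ exceeding $C_1\log m$, for a large constant $C_1$. Let $n=(p+1)J'$ be the least multiple of $(p+1)Q$ with $n\ge m$, and put $a=k+n-1$.

We claim that the term $\binom a{J'}c_0$ dominates in Lemma \ref{coeff}. For $1\le i\le Q-k$, use (\ref{ratio}) with $J'$ in place of $J$. Since $Q\mid J'$ and $a-J'=pJ'+k-1$, the valuation of the $i$-th term exceeds that of the leading term by at least
\[\log_pQ-2\log_p(k+i)+2i/3-v_p(c_0),\]
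which is positive for large $Q$. For $i>Q-k$, the excess is at least $2(Q-k)/3-\log_pa-v_p(c_0)$, which is positive for large $C_1$. Thus
\begin{equation}\label{near}
v_p(c_n)=-n/(p+1)+O(\log m),\qquad0\le n-m=O(\log m).
\end{equation}

Substitute (\ref{points}) into $p^{m/(p+1)}\Psi_m$, and view the result as a power series in $z$ and $\bar z$. By Lemma \ref{coeff}, its coefficients of total degree $j$ have valuation at least $j/(p+1)$. The coefficient of $z^{n-m}$ is $p^{m/(p+1)+n-m}\binom nmc_n$. So by (\ref{near}) the least valuation of a coefficient is some $\rho=O(\log m)$. Both properties survive the substitution $z=x_1+x_2\vartheta$, $\bar z=x_1-x_2\vartheta$.

Consider a series in one variable with these two properties. By Weierstrass preparation, it is a constant of valuation $\rho$, times a unit series, times a monic integral polynomial of degree $e\le(p+1)\rho$. The $e$-th finite difference of the polynomial is $e!$. So at some integer the series has valuation at most $\rho+e/(p-1)\le3\rho$. Apply this first in $x_1$, to the coefficient of a suitable power of $x_2$, and then in $x_2$. We find $z\in\Z_{p^2}$ with $v_p(\Psi_m)\le-m/(p+1)+9\rho$. Since $v_p(m!)\le m/(p-1)$, the upper bound follows.
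\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}(3)]
Only the criterion for $k<p$ remains. In this case $m_0=p+1-k$, and $\fil(\wt f)=k$, because a non-zero cusp form has positive filtration. By Proposition \ref{inert}(2), $\mu(r)=0$ for $r\le p-k$.

Let $m_0\le r\le p-1$, so that $k\ge2$. Put $f_1=\theta^{m_0}\wt f$, which occurs in weight $2p+2-k$. We have
\[\theta^{k-2}f_1=\theta^{p-1}\wt f=\wt f-\wt a_p\,\wt f(\mathbf q^p).\]
This has filtration $pk$ if $a_p$ is a unit, and $k$ otherwise. The operator $\theta$ raises the filtration by at most $p+1$, and by exactly $p+1$ when the filtration is prime to $p$ \cite{Ka77}. Now $(2p+2-k)+(k-2)(p+1)=pk$, and the earlier terms of this progression are prime to $p$. Hence $\fil(f_1)=2p+2-k$ if and only if $a_p$ is a unit. That is, $\mu(m_0)=0$ if and only if $a_p$ is a unit.

If $r>m_0$, then $k\ge3$, and we claim that $\fil(f_1)\ge p+3-k$. Otherwise $1\le\fil(f_1)\le4-k$. This forces $k=3$, $\fil(f_1)=1$ and $\wt a_p=0$. Then $\wt f=\theta f_1$ would have filtration $p+2$, which is false. So $\mu(r)=0$ for $m_0<r\le p-1$.

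Finally, suppose that $J+r\le p-1$. If $r\le p-k$, then $\prod_{0\le j<J}(k+r+j)$ is prime to $p$ exactly when $J+r\le p-k$. If $r>p-k$, then all its factors lie strictly between $p$ and $2p$. Proposition \ref{inert}(1) now gives the conditions (a), (b) and (c).
\end{proof}

\end{document}
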